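\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\tr}{\mathsf{T}}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Linear constraint systems and approximate graph isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the query complexity of testing isomorphism of bounded-degree graphs, answering a question of Goldreich. For every degree bound $d\geq 3$ it is linear in the number of vertices, even if one graph is known in advance and the queries are quantum. The hard instances are the homogeneous and inhomogeneous covers of a linear constraint system, which Corey, Schmidt and Wack used to build quantum isomorphic matroids. We also turn these covers into regular graphs that share almost no edges under any bijection. As a consequence, for every $\delta>0$ there is a degree $d$ for which it is $\NP$-hard to tell whether two $d$-regular graphs can be matched on all but an arbitrarily small fraction of their edges, or on at most a $\delta$ fraction. Finally, we find quantum isomorphic graphs that can be matched on at most a $\delta$ fraction of their edges.
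\end{abstract}

\maketitle

\section{Introduction}

Luks showed in the early 1980s that isomorphism of graphs of bounded degree is decidable in polynomial time \cite{Luks}. His algorithm reads both graphs in full, and it gives the same answer for two graphs that differ in a few edges as for two graphs that have nothing in common. In this paper, we study bounded-degree isomorphism from the viewpoint of approximation. Let $G$ and $H$ be graphs with the same number of vertices and the same number $m\geq1$ of edges. Their \emph{overlap} is
\[
\ov(G,H)=\frac1m\max_{\sigma}\bigl|\{xx'\in E(G) : \sigma(x)\sigma(x')\in E(H)\}\bigr|,
\]
where $\sigma$ ranges over the bijections $V(G)\to V(H)$. It equals $1$ exactly when $G\cong H$.

Our starting point is a construction of Corey, Schmidt and Wack \cite[\S4]{CSW}. They attach a linear equation to each nonbasis of a rank $3$ sparse paving matroid. Replacing each point by its two possible values, and each nonbasis by the solutions of its equation, gives a matroid $M_S$. The homogeneous equations give a second matroid $M_{hom}$. Players who can win the game of the linear system can also win the isomorphism game on $M_{hom}$ and $M_S$, by translating each question by their solution. For graphs this idea goes back to Cai, F\"urer and Immerman \cite{CFI}, and its quantum form to Atserias et al.\ \cite{AMR}.

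In \cite{CSW} the translation is applied to quantum solutions. We apply it to two other weak kinds of solvability: systems that look solvable to anyone who reads few equations, and systems that are solvable after dropping a few equations. Most of the work lies in the converse direction, where we must show that \emph{every} bijection destroys almost all edges. The examples in \cite{CSW} are far from having this property, as the identity map matches $20$ of their $24$ nonbases.

In the bounded-degree model of property testing \cite{GR}, an algorithm may ask for the $j$th neighbor of any vertex of an $N$-vertex graph. It must tell isomorphic graphs from graphs that differ in a linear number of edges under every bijection; we review the model in \S\ref{sec:reminders}. A constant number of queries suffices for hyperfinite graphs, such as planar graphs or graphs of maximum degree $2$ \cite{NS}. For graphs whose components have polylogarithmic size, Goldreich \cite{Gol19} showed that the complexity is $\widetilde\Theta(N^{1/2})$ if one graph is fixed and $\widetilde\Theta(N^{2/3})$ if both are unknown. He left the general case open, and it is one of the problems singled out in his survey \cite{Gol21}. Goldreich and Tauber \cite{GT} later showed that $\widetilde O(N^{1/2})$ queries suffice for almost all fixed regular graphs. As far as we know, these exponents have remained the best lower bounds, and no sublinear upper bound was known. Our main result settles the problem.

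\begin{introthm}[cf.\ Theorem \ref{thm:testing}]\label{thm:A}
For every $d\geq3$ there is an $\varepsilon>0$ such that testing isomorphism of $N$-vertex graphs of maximum degree $d$, with proximity parameter $\varepsilon$, has query complexity $\Theta(N)$. The lower bound holds even if one graph is fixed and the tester makes quantum queries.
\end{introthm}

For large constant degree we prove more: linearly many queries are needed even to tell overlap $1$ from overlap at most $\delta$, see Theorem \ref{thm:gap-testing}.

Next, suppose that both graphs may be read in full but running time is limited. O'Donnell, Wright, Wu and Zhou \cite{OWWZ} showed that overlap $1-\eta$ is hard to tell from overlap $1-\varepsilon_0$, for a small absolute constant $\varepsilon_0$, under Feige's hypothesis on random 3XOR. Makarychev, Manokaran and Sviridenko \cite{MMS} obtained the gap $1-\eta$ versus $\eta$ by a randomized reduction from unique games. Our reduction is deterministic and uses neither hypothesis. It also fixes the degree before $\eta$ is chosen, which to our knowledge was not known under any hypothesis.

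\begin{introthm}[cf.\ Theorem \ref{thm:hardness}]\label{thm:B}
For every $\delta\in(0,1/2]$ there is a $d\leq\delta^{-O(1)}$ such that, for every $\eta>0$, it is $\NP$-hard to distinguish pairs of $d$-regular graphs of overlap at least $1-\eta$ from pairs of overlap at most $\delta$.
\end{introthm}

For $\eta=0$ this problem is solved by Luks's algorithm. So that algorithm has no robust version unless $\mathsf P=\NP$, and we show that this is already the case for maximum degree $3$. The same construction, applied to the magic square system used in \cite{CSW}, shows that quantum isomorphism gives no lower bound on the overlap.

\begin{introthm}[cf.\ Theorem \ref{thm:quantum}]\label{thm:C}
For every $\delta>0$ there are quantum isomorphic regular graphs whose overlap is at most $\delta$.
\end{introthm}

Several ingredients of the proofs are borrowed. The closest earlier work is \cite{OWWZ}, where graphs built from random 3XOR instances are shown to have overlap bounded away from $1$. Hiding a planted solution by limited independence is the method of Bogdanov, Obata and Trevisan \cite{BOT}, carried over to quantum queries in \cite{AMSS}. Random constraints drawn from a code of dual distance $3$ are familiar from integrality gaps, see \cite{Tulsiani}. Vertices are blown up to clouds joined by random graphs in \cite{MMS}. Labeling by many small, mutually distant graphs found by exhaustive search is a device of Goldreich and Wigderson \cite{GW}.

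\section{Linear systems and their covers}

In this section, we attach a graph to each linear system and record how solutions give rise to bijections. We also describe a way to lower the degree of a graph to $3$.

\subsection{Overlap basics}\label{sec:basics}
Graphs are finite and simple unless we say otherwise. A map from a subset of $V(G)$ to $V(H)$ \emph{preserves} the edge $xx'$ if it is defined at $x$ and $x'$ and their images are adjacent. Suppose $G$ and $H$ have equally many vertices and $m$ edges each. We use three simple facts.
\begin{itemize}
\item A partial injection extends to a bijection, so it preserves at most $m\ov(G,H)$ edges. Hence adding equally many isolated vertices to both graphs does not change the overlap.
\item If a bijection fails to preserve exactly $k$ edges, and we use it to identify the vertex sets, then the symmetric difference of the edge sets has size $2k$.
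\item If both graphs are $d$-regular and bipartite, then $\ov(G,H)\geq1/d$, since both have perfect matchings.
\end{itemize}

\subsection{Covers}
Fix a finite field $\F$, a finite set $I$, and a subspace $C\subseteq\F^I$. A \emph{scheme} consists of a set $V$ of variables, a set $E$ of constraints, and, for each $e\in E$, distinct variables $v(e,i)$ indexed by $i\in I$. Two constraints may have the same variables. For $z\in\F^V$, write $z|_e=(z_{v(e,i)})_{i\in I}$.

A \emph{system} $\Sigma$ is a scheme together with a right-hand side $b=(b_e)_{e\in E}$, where $b_e\in\F^I$. The assignment $z$ \emph{satisfies} $e$ if $z|_e\in b_e+C$. We denote by $\val(\Sigma)$ the largest fraction of constraints that one assignment satisfies.

\begin{definition}
The \emph{cover} $X_b$ is the bipartite graph with left vertices $E\times C$ and right vertices $V\times\F$, in which $(e,c)$ is adjacent to $(v(e,i),\,c_i+b_{e,i})$ for each $i\in I$. The \emph{color} of $(e,c)$ is $e$, and the color of $(v,a)$ is $v$. We call $X_0$ the \emph{homogeneous cover}.
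\end{definition}

The colors are only a tool in the proofs. The bijections in the definition of $\ov$ need not respect them.

\begin{example}\label{ex:parity}
Let $\F=\F_2$, $I=\{1,2,3\}$, and let $C$ consist of the words of even weight. Then each constraint prescribes the sum of three variables, and we call $\Sigma$ a \emph{parity system}. It is \emph{$B$-regular} if every variable lies in exactly $B$ constraints. In this case, left vertices have degree $3$ and right vertices have degree $2B$.

The magic square system \cite{Mermin} has the cells of a $3\times3$ grid as variables and the rows and columns as constraints. One of the six sums is required to be $1$ and the others $0$. It is $2$-regular and has value $5/6$. Its covers $X_0$ and $X_b$ are the point--nonbasis incidence graphs of the two $18$-element matroids of \cite{CSW}.
\end{example}

The next lemma is the classical form of the strategy in \cite[\S4.3]{CSW}.

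\begin{lemma}\label{lem:translate}
For $z\in\F^V$, define $\varphi_z\colon V(X_0)\to V(X_b)$ by
\[
\varphi_z(v,a)=(v,a+z_v),\qquad
\varphi_z(e,c)=\begin{cases}(e,\,c+z|_e-b_e)&\text{if $z$ satisfies $e$,}\\ (e,c)&\text{otherwise.}\end{cases}
\]
Then $\varphi_z$ is a color-preserving bijection. It preserves all edges at $(e,c)$ whenever $z$ satisfies $e$. In particular, $X_0\cong X_b$ if $\val(\Sigma)=1$.
\end{lemma}

\begin{proof}
On each color class, $\varphi_z$ is a translation. Suppose $z$ satisfies $e$. The $i$th neighbor of $(e,c)$ in $X_0$ is $(v(e,i),c_i)$. Its image is $(v(e,i),c_i+z_{v(e,i)})$, which is the $i$th neighbor of $\varphi_z(e,c)$ in $X_b$.
\end{proof}

\subsection{Splitting vertices}
Let $G$ have $m$ edges and minimum degree at least $2$. For each vertex $x$, choose a rooted tree in which every non-leaf has two children, and label its leaves bijectively by the edges at $x$. Attach a pendant vertex to the root and call the result $T_x$. A \emph{splitting} $G'$ of $G$ is the disjoint union of the $T_x$, together with a \emph{link} joining the two leaves labeled by each edge of $G$.

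The tree $T_x$ has $2\deg(x)$ vertices, so $G'$ has $4m$ vertices and $5m-|V(G)|$ edges. In $G'$, the labeled leaves have degree $2$, the pendant vertices have degree $1$, and all other vertices have degree $3$.

\begin{lemma}\label{lem:split}
Suppose $G$ and $H$ have equally many vertices, $m$ edges each, and all degrees between $2$ and $d$. For any splittings $G'$ and $H'$, every bijection $V(G')\to V(H')$ fails to preserve at least $(1-\ov(G,H))m/(4d)$ edges.
\end{lemma}

\begin{proof}
Identify the vertex sets by a bijection that fails to preserve $k$ edges. At most $4k$ vertices have different neighborhoods in $G'$ and $H'$. Call $x\in V(G)$ \emph{intact} if $T_x$ contains none of them.

Let $x$ be intact. Every edge of $T_x$ has an end of degree $3$, so it is not a link of $H'$. Hence $T_x$ lies in one tree $T_y$ of $H'$. An edge of $H'$ that leaves $T_x$ starts at a labeled leaf of $T_x$. This vertex has degree $2$ in $H'$, so it meets only one tree edge of $H'$, namely its edge in $T_x$. The leaving edge is therefore a link. As $T_y$ is connected, $T_x=T_y$.

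The map $x\mapsto y$ is injective on intact vertices and preserves all edges between them. At most $4kd$ edges of $G$ have an end that is not intact, so $m\ov(G,H)\geq m-4kd$.
\end{proof}

\section{Testing isomorphism}

We begin this section by recalling the query model. We then construct a scheme whose solvable right-hand sides cannot be told from random ones with few queries, although a random right-hand side gives a cover of small overlap with $X_0$. Theorem \ref{thm:A} follows by splitting.

\subsection{Reminders on property testing}\label{sec:reminders}
A graph on $[N]=\{1,\dots,N\}$ of maximum degree at most $d$ is given by an oracle $g$. The value $g(x,j)$ is the $j$th neighbor of $x$, or $0$ if there is none. A quantum query applies the unitary $|x,j,a\rangle\mapsto|x,j,a+g(x,j)\rangle$, with addition modulo $N+1$. Quantum algorithms can simulate randomized ones with the same number of queries.

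Two such graphs are \emph{$\varepsilon$-far} if their edge sets differ in more than $\varepsilon dN$ edges under every bijection. A \emph{tester} accepts isomorphic graphs, and rejects $\varepsilon$-far graphs, with probability at least $2/3$. In the \emph{fixed-graph} version, the tester may depend on one graph $H$ in any way, and the complexity is the worst case over $H$. In the \emph{two-graph} version, both graphs are given by oracles. A lower bound for the first version holds for the second, and $2dN$ queries suffice for both.

We need the following standard form of the polynomial method \cite{BBCMW}.

\begin{lemma}\label{lem:poly}
Consider oracles $g_b$ indexed by right-hand sides $b$. Suppose that, for each query $(x,j)$, the answer $g_b(x,j)$ is a function of at most one $b_e$. If two distributions of $b$ have the same marginals on every set of at most $2T$ constraints, then a quantum algorithm with $T$ queries has the same average acceptance probability under both.
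\end{lemma}

\begin{proof}
Each matrix entry of the query unitary depends on at most one $b_e$, and the other steps do not depend on $b$. So each final amplitude is a sum of functions of at most $T$ of the $b_e$. The acceptance probability is then a sum of functions of at most $2T$ of them.
\end{proof}

\subsection{A random scheme}
Fix $\delta\in(0,1)$. Choose a power of two $q$ so large that $t=\lfloor\delta q/4\rfloor$ satisfies
\begin{equation}\label{eq:q}
t\geq3\qquad\text{and}\qquad q^4/t!\leq4^{-4/\delta}.
\end{equation}
Then choose an integer $\Delta$ with
\begin{equation}\label{eq:Delta}
\delta\Delta\geq48q^2\qquad\text{and}\qquad\Delta\geq4q^2\log_2(8q^3\Delta+1),
\end{equation}
and set $\kappa=(30\cdot4^q\Delta)^{-2}$. In the rest of this section, $\F=I=\F_q$ and
\[
C=\{(\lambda+\mu i)_{i\in\F_q} : \lambda,\mu\in\F_q\}.
\]
We call $\mu$ the \emph{slope} of the word. Any two coordinates of $C$ take all pairs of values, so every nonzero word of the dual code $C^\perp$ has weight at least $3$.

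Given a scheme, a \emph{planted} right-hand side is $b_e=z|_e+c^{(e)}$, where $z\in\F_q^V$ and the words $c^{(e)}\in C$ are uniform and independent. The assignment $z$ satisfies all constraints, so $X_b\cong X_0$ by Lemma \ref{lem:translate}.

\begin{proposition}\label{prop:scheme}
For all large $n$, there is a scheme with the following properties.
\begin{enumerate}
\item We have $|V|\leq qn$ and $\Delta n/2\leq|E|\leq\Delta n$. Each variable lies in at least one and at most $8q\Delta$ constraints.
\item For planted $b$, any $\lfloor\kappa n\rfloor$ of the $b_e$ are independent and uniform in $\F_q^I$.
\item For uniform $b$, we have $\ov(X_0,X_b)\leq\delta$ with probability at least $1-2^{-\Delta n/4}$.
\end{enumerate}
\end{proposition}

We obtain this scheme by pruning a random one. Take disjoint sets $V_i$ of $n$ variables for $i\in I$, and take $m=\Delta n$ constraints. Choose all $v(e,i)\in V_i$ uniformly and independently. Let $W=(\bigcup_iV_i)\times\F_q$, so that $|W|=q^2n$. We say that the point $(v,a)\in W$ lies \emph{over} $v$. First, we prove two lemmas about this random scheme.

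A \emph{dependency} is a nonzero family $(y_e)$ of words in $C^\perp$ such that $\sum_e\langle y_e,z|_e\rangle=0$ for all assignments $z$. Its \emph{size} is the number of nonzero $y_e$.

\begin{lemma}\label{lem:dependency}
With probability at least $8/9$, there is no dependency of size at most $\kappa n$.
\end{lemma}

\begin{proof}
Consider a dependency of size $s$ and its support $J=\{(e,i): y_{e,i}\neq0\}$. We have $3s\leq|J|\leq qs$. Every variable that occurs as $v(e,i)$ with $(e,i)\in J$ does so at least twice.

There are at most $\binom ms2^{qs}$ candidates for $J$. Fix one and reveal its variables in a fixed order. At least $3s/2$ of them must repeat an earlier one, and each does so with conditional probability at most $s/n$. This happens with probability at most $2^{qs}(s/n)^{3s/2}$. As $\binom ms\leq(3m/s)^s$, the probability of a dependency of size at most $\kappa n$ is at most
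\[
\sum_{1\leq s\leq\kappa n}\bigl(3\cdot4^q\Delta\sqrt{s/n}\bigr)^s\leq\sum_{s\geq1}10^{-s}=\frac19.\qedhere
\]
\end{proof}

Let $\tau$ be a partial injection from $W$ to $W$. For a constraint $f$, let $U_f$ be the set of variables $v$ such that $\tau$ sends some point over $v$ to a point over a variable of $f$. There are $q^2$ points over the variables of $f$, so $|U_f|\leq q^2$. We say that $\tau$ \emph{displaces} $e$ if three variables of $e$ lie in $U_f$ for some $f\neq e$.

\begin{lemma}\label{lem:displace}
With probability $1-o(1)$ as $n\to\infty$, every partial injection $\tau$ displaces at most $\delta m/8$ constraints.
\end{lemma}

\begin{proof}
Suppose $\tau$ displaces more than $\delta m/8$ constraints, and choose a witness $f(e)\neq e$ for each of them. In the graph with edges $\{e,f(e)\}$, no subgraph has more edges than vertices, so this graph is $3$-colorable. Hence there is a set $R$ of at least $\delta m/24$ displaced constraints whose witnesses all lie outside $R$.

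Now fix $\tau$ and $R$, and condition on the variables of the constraints outside $R$. This determines $U_f$ for all $f\notin R$. A given $e\in R$ has three variables in one of these sets with probability at most $mq^3(q^2/n)^3$, which is at most $1/n$ for large $n$. These events are independent for different $e\in R$. A union bound over $\tau$ and $R$ bounds the failure probability by
\[
(q^2n+1)^{q^2n}\,2^{\Delta n}\,n^{-\delta\Delta n/24}.
\]
This tends to $0$, since $\delta\Delta/24\geq2q^2$ by \eqref{eq:Delta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scheme}]
Call a constraint \emph{crowded} if one of its variables lies in at least $8q\Delta$ other constraints. For each $(e,i)$, the expected number of other constraints containing $v(e,i)$ is at most $\Delta$. By Markov's inequality, $e$ is crowded with probability at most $1/8$. Applying the inequality again, more than $m/2$ constraints are crowded with probability at most $1/4$.

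So for large $n$ we may fix an outcome that has at most $m/2$ crowded constraints and satisfies the conclusions of Lemmas \ref{lem:dependency} and \ref{lem:displace}. Let $E$ be the set of constraints that are not crowded, and let $V$ be the set of their variables. Then (1) holds.

For (2), let $S\subseteq E$ with $|S|\leq\kappa n$. The map $(z,(c^{(e)}))\mapsto(b_e)_{e\in S}$ is linear. A nonzero linear form vanishing on its image would be a dependency of size at most $|S|$. So the map is surjective, and $(b_e)_{e\in S}$ is uniform.

We turn to (3). Call a partial injection $\tau$ of $W$ \emph{local} if, for each point $w$ in its domain, $w$ and $\tau(w)$ lie over variables of a common constraint in $E$. By (1), there are at most $(8q^3\Delta+1)^{q^2n}$ local partial injections. Say that $\tau$ \emph{matches} $e\in E$ if there are $c,c'\in C$ such that $\tau$ sends at least $t$ neighbors of $(e,c)$ in $X_0$ to neighbors of $(e,c')$ in $X_b$.

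Fix $\tau$, $e$, $c$, $c'$ and $t$ neighbors of $(e,c)$ in $X_0$. The vertex $(e,c')$ has one neighbor over each variable of $e$. So the images of the $t$ points can all be neighbors of $(e,c')$ only if they lie over $t$ distinct variables of $e$, and then this event prescribes $t$ coordinates of $b_e$. Thus $\tau$ matches $e$ with probability at most
\[
q^4\binom qtq^{-t}\leq\frac{q^4}{t!}\leq4^{-4/\delta}.
\]
These events are independent for different $e$. Hence $\tau$ matches at least $\delta|E|/4$ constraints with probability at most $2^{|E|}4^{-|E|}\leq2^{-\Delta n/2}$. By \eqref{eq:Delta} and a union bound, with probability at least $1-2^{-\Delta n/4}$, every local $\tau$ matches fewer than $\delta|E|/4$ constraints. Fix such a $b$.

Let $\sigma\colon V(X_0)\to V(X_b)$ be a bijection, and let $\tau$ be its restriction to the right vertices that it sends to right vertices. The graph $X_0$ has $q^2|E|$ left vertices, each of degree $q$. We sort the preserved edges by their left end $(e,c)$ into four cases. Each case accounts for at most a $\delta/4$ fraction of all edges.

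\medskip
\noindent\textbf{Case 1:} $\sigma(e,c)$ is a right vertex. There are at most $q^2n$ such $(e,c)$, which is a fraction at most $2/\Delta\leq\delta/4$ of the left vertices.

\medskip
\noindent\textbf{Case 2:} Fewer than $t$ edges at $(e,c)$ are preserved. These edges form a fraction at most $t/q\leq\delta/4$.

\medskip
\noindent\textbf{Case 3:} At least $t$ edges at $(e,c)$ are preserved, and $\sigma(e,c)=(f,c')$ with $f\neq e$. Since $t\geq3$, the map $\tau$ displaces $e$. There are at most $\delta m/8\leq\delta|E|/4$ such constraints.

\medskip
\noindent\textbf{Case 4:} At least $t$ edges at $(e,c)$ are preserved, and $\sigma(e,c)=(e,c')$. Then the largest local restriction of $\tau$ matches $e$. There are fewer than $\delta|E|/4$ such constraints.

\medskip
\noindent Therefore $\ov(X_0,X_b)\leq\delta$.
\end{proof}

\subsection{The lower bounds}

\begin{theorem}\label{thm:gap-testing}
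For every $\delta\in(0,1)$ there are $d$ and $\alpha>0$ with the following property. For all large $N$, there is an $N$-vertex graph $H$, of maximum degree at most $d$ and with at least $\alpha N$ edges, such that $\alpha N$ quantum queries are needed to distinguish graphs isomorphic to $H$ from graphs $G$ with $\ov(H,G)\leq\delta$, with error probability at most $1/3$.
\end{theorem}

\begin{proof}
Let $n=\lfloor N/(4q^3\Delta)\rfloor$ and take the scheme of Proposition \ref{prop:scheme}. The graphs $X_b$ have a common vertex set of size at most $N$, maximum degree at most $d=8q^2\Delta$, and $q^3|E|=\Omega(N)$ edges. Pad them to $N$ vertices with isolated vertices, and let $H=X_0$.

List the neighbors of $(e,c)$ in the order of $i$. For $v\in V_i$, the neighbors of $(v,a)$ are the pairs $(e,c)$ with $v(e,i)=v$ and $c_i=a-b_{e,i}$. There is one for each such $e$ and each slope $\mu$, and we list them in the order of $(e,\mu)$. Each answer of the oracle then depends on at most one $b_e$.

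A correct algorithm accepts $X_b$ with probability at least $2/3$ for planted $b$. For uniform $b$, it accepts with probability at most $1/3+2^{-\Delta n/4}$ by Proposition \ref{prop:scheme}(3). By Proposition \ref{prop:scheme}(2) and Lemma \ref{lem:poly}, it makes more than $\kappa n/2$ queries.
\end{proof}

\begin{theorem}\label{thm:testing}
Let $d\geq3$. There is an $\varepsilon>0$ such that both versions of isomorphism testing, for $N$-vertex graphs of maximum degree at most $d$ and proximity parameter $\varepsilon$, have randomized and quantum query complexity $\Theta(N)$.
\end{theorem}

\begin{proof}
Only the lower bound for the fixed-graph version needs proof. Take $\delta=1/2$ and the covers $X_b$ from the previous proof, before padding. Their degrees lie between $q$ and $d_0=8q^2\Delta$. We choose splittings $X_b'$ that are compatible with translations.

Identify $\F_q$ with $\F_2^j$ as an additive group. The \emph{prefix tree} has the binary strings of length at most $j$ as vertices, and its leaves are the elements of $\F_q$. Every translation of $\F_q$ extends to an automorphism of this tree.

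At a left vertex, use the prefix tree with the $i$th edge at the leaf $i$. For each variable $v$, fix a rooted binary tree whose leaves are the constraints containing $v$ (a single vertex if there is only one), and identify each leaf with the root of a copy of the prefix tree. Use this tree at every vertex $(v,a)$. The edge to $(e,c)$ is placed in the copy below $e$, at the slope of $c$.

The trees do not depend on $b$, and the other end of the link at a given leaf depends on one $b_e$. So Lemma \ref{lem:poly} applies to the graphs $X'_b$. They have maximum degree $3$ and $4q^3|E|\leq N$ vertices. We pad them to $N$ vertices and let $H=X_0'$.

If $b$ is planted, then $\varphi_z(e,c)=(e,c-c^{(e)})$. This isomorphism keeps the index $i$ of every edge and adds a constant to all slopes belonging to $e$. Hence it extends to an isomorphism $X_0'\to X_b'$. If $\ov(X_0,X_b)\leq1/2$, then by Lemma \ref{lem:split} every bijection from $X_0'$ to $X_b'$ fails to preserve at least $q^3|E|/(8d_0)=\Omega(N)$ edges. So $X_b'$ is $\varepsilon$-far from $H$ for a constant $\varepsilon=\varepsilon(d)>0$. As in the previous proof, a tester makes more than $\kappa n/2$ queries.
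\end{proof}

\section{Amplifying the gap}

The previous section relied on the randomness of the scheme. In this section, we obtain small overlap from an arbitrary regular parity system that is far from solvable. We first amplify the gap for color-preserving maps by taking products, and then we remove the colors.

\begin{theorem}\label{thm:transfer}
Fix $B\geq2$ and $\beta>0$. There is a constant $K$ such that the following holds for every $\delta\in(0,1/2]$. There are integers $r\geq1$ and $d\leq\delta^{-K}$, and a polynomial-time algorithm that sends each $B$-regular parity system $\Sigma$ to a pair $(G,H)$ of $d$-regular bipartite graphs with equally many vertices, such that
\begin{enumerate}
\item $\ov(G,H)\geq\val(\Sigma)^{2r}$, and
\item $\ov(G,H)\leq\delta$ if $\val(\Sigma)\leq1-\beta$.
\end{enumerate}
\end{theorem}

\subsection{Colored pairs and their products}
A \emph{colored pair} $P=(X,Y)$ consists of two bipartite graphs, each with a left and a right side, and a coloring $\chi$ of their vertices. We require that $X$ and $Y$ have the same positive number of edges, that each color occurs equally often in $X$ and $Y$, and that no color occurs both on a left and on a right vertex.

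Let $\ov_\chi(P)$ be the largest fraction of the edges of $X$ preserved by a color-preserving bijection $V(X)\to V(Y)$. Let $\omega(P)$ be the largest fraction preserved by a color-preserving map, not necessarily injective.

\begin{lemma}\label{lem:base}
For a parity system $\Sigma$, the pair $P=(X_0,X_b)$ satisfies
\[
\ov_\chi(P)\geq\val(\Sigma)\qquad\text{and}\qquad\omega(P)\leq1-\frac{1-\val(\Sigma)}{12}.
\]
\end{lemma}

\begin{proof}
The first inequality follows from Lemma \ref{lem:translate}. Given a color-preserving map $\psi$, define $z$ by $\psi(v,0)=(v,z_v)$. If $\psi$ preserves the three edges at $(e,0)$, then $z$ satisfies $e$. So each constraint violated by $z$ loses at least one of its $12$ edges.
\end{proof}

The \emph{transpose} $P^\tr$ is obtained by exchanging left and right. The \emph{product} $X\otimes X'$ has as left vertices the pairs of left vertices, and as right vertices the pairs of right vertices. Two pairs are adjacent if they are adjacent in both coordinates, and a pair is colored by its pair of colors. For $P'=(X',Y')$, set $P\otimes P'=(X\otimes X',Y\otimes Y')$. We have
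\begin{equation}\label{eq:product}
\ov_\chi(P\otimes P')\geq\ov_\chi(P)\ov_\chi(P')\qquad\text{and}\qquad\omega(P\otimes P')\leq\omega(P).
\end{equation}
For the first inequality, take the product of two bijections. For the second, fix the two ends of an edge of $X'$ in the second coordinate, project the images to the first coordinate, and average over this edge.

The number $\omega(P)$ is the classical value of a nonlocal game. The referee picks a uniform edge of $X$ and sends its left end to Alice and its right end to Bob. Each player returns a vertex of $Y$ of the color received, and they win if the answers are adjacent. The game of $P^{\otimes r}$ is the $r$-fold parallel repetition of the game of $P$. We use the following theorem of Raz \cite{Raz}.

\begin{theorem}\label{thm:raz}
For all $s\geq1$ and $\beta'>0$ there is a $\lambda<1$ with the following property. If a two-player game has at most $s$ answers to each question and classical value at most $1-\beta'$, then its $r$-fold parallel repetition has classical value at most $\lambda^r$ for all $r\geq1$.
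\end{theorem}

\subsection{Removing the colors}

\begin{proposition}\label{prop:decolor}
Let $d,s\geq1$ and $\delta\in(0,1)$, and set $\theta=\delta^2/(24d^2)$ and $D=\lceil2/\theta^2\rceil$. There is a polynomial-time algorithm with the following behavior. Its input is a colored pair $P=(X,Y)$ of $d$-regular graphs in which each color occurs at most $s$ times per graph. Its output is a pair $(X^*,Y^*)$ of $dD$-regular bipartite graphs with equally many vertices, such that
\[
\ov_\chi(P)\leq\ov(X^*,Y^*)\leq\omega(P)+\frac sd+\delta.
\]
\end{proposition}

We replace each edge by a small bipartite graph that encodes the colors of its ends. The next lemma provides these graphs. For $\Lambda\subseteq[L]\times[L]$, write $\Lambda^\tr=\{(j,i):(i,j)\in\Lambda\}$.

\begin{lemma}\label{lem:gadgets}
Fix $\theta\in(0,1/2]$ and $D=\lceil2/\theta^2\rceil$. Given $M$, one can compute in time polynomial in $M$ an integer $L$ and sets $\Lambda_1,\dots,\Lambda_M\subseteq[L]\times[L]$, each with exactly $D$ elements in every row and column, such that
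\begin{enumerate}
\item $|\Lambda_k\cap(S\times T)|\leq D|S||T|/L+\theta DL$ for all $k$ and all $S,T\subseteq[L]$;
\item for $k\neq k'$ and all permutations $\rho,\rho'$ of $[L]$, the set $(\rho\times\rho')(\Lambda_k)$ meets each of $\Lambda_{k'}$ and $\Lambda_{k'}^\tr$ in at most $\theta DL$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell$ be the least integer with $\ell\geq81D^22^D$ and $\ell^\ell\geq4M$. Set $L=D\ell$ and identify $[L]$ with $[D]\times[\ell]$. A \emph{candidate} is a set
\[
\Lambda=\bigl\{\bigl((a,i),(a',\pi_{aa'}(i))\bigr) : a,a'\in[D],\ i\in[\ell]\bigr\},
\]
where the $\pi_{aa'}$ are permutations of $[\ell]$. It has $D$ elements in every row and column. Choose the permutations uniformly and independently.

For fixed $S$ and $T$, the number $|\Lambda\cap(S\times T)|$ has mean $|S||T|/\ell=D|S||T|/L$. It is a sum of independent hypergeometric variables with at most $DL$ draws in total. The moment generating function of a hypergeometric variable is at most that of the corresponding binomial variable \cite[Thm.~4]{Hoeffding}. So Hoeffding's bound applies, and the mean is exceeded by more than $\theta DL$ with probability at most $\exp(-2\theta^2DL)\leq\exp(-4L)$. There are $4^L$ pairs $(S,T)$, so at least half of the candidates satisfy (1).

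For $j\leq\ell$ we have $\ell(\ell-1)\cdots(\ell-j+1)\geq(\ell!)^{j/\ell}\geq(\ell/3)^j$. Hence any $k$ given pairs all lie in $\Lambda$ with probability at most $(3/\ell)^k$. Since $\theta D\geq4$, a fixed set of size $DL$ meets $\Lambda$ in more than $\theta DL$ elements with probability at most $2^{DL}(3/\ell)^{4L}$.

Say that two candidates \emph{conflict} if they violate (2); this relation is symmetric. The fraction of candidates that conflict with a given one is at most
\[
2L^{2L}\,2^{DL}\,(3/\ell)^{4L}=2\bigl(81D^22^D/\ell^2\bigr)^L\leq2\ell^{-\ell}\leq\frac1{2M}.
\]
So we may choose $\Lambda_1,\dots,\Lambda_M$ greedily among the candidates satisfying (1).

By the minimality of $\ell$, we have $\ell^\ell=O(M^2)$. The numbers of candidates, of pairs $(\rho,\rho')$ and of pairs $(S,T)$ are all at most $(\ell^\ell)^{O(D^2)}$. Thus exhaustive search takes polynomial time.
\end{proof}

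\begin{proof}[Proof of Proposition \ref{prop:decolor}]
The \emph{type} of an edge of $X$ or $Y$ is the pair formed by the colors of its left and right ends. Use Lemma \ref{lem:gadgets} to assign a different set $\Lambda_k$ to each type $k$ that occurs. The graph $X^*$ has vertex set $V(X)\times[L]$. For each edge $xx'$ of type $k$, with $x$ on the left, it has the $DL$ edges $(x,i)(x',j)$ with $(i,j)\in\Lambda_k$. Define $Y^*$ in the same way. Both graphs are bipartite and $dD$-regular.

If a color-preserving bijection $\varphi$ preserves $xx'$, then $\varphi\times\mathrm{id}$ preserves all edges above $xx'$. This gives the first inequality.

For the second, let $\sigma\colon V(X^*)\to V(Y^*)$ be a bijection. For $x\in V(X)$ and $y\in V(Y)$, set
\[
S_{xy}=\{i\in[L] : \sigma(x,i)\in\{y\}\times[L]\},\qquad p_{xy}=|S_{xy}|/L.
\]
Then $\sum_yp_{xy}=1$. Let $\gamma=\delta/(4d)$. Fix an edge $xx'$ of type $k$, with $x$ on the left. Every preserved edge above it corresponds to an element of $\Lambda_k\cap(S_{xy}\times S_{x'y'})$ for an ordered pair $(y,y')$ of adjacent vertices of $Y$. Call $y$ \emph{heavy} if $p_{xy}>\gamma$. At most $d/\gamma$ such ordered pairs have $y$ heavy. We count the preserved edges in four cases.

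\medskip
\noindent\textbf{Case 1:} $y$ is not heavy. Partition these vertices greedily into at most $2/\gamma$ groups $Q$, each with $\sum_{y\in Q}p_{xy}\leq2\gamma$. Let $S_Q$ be the union of the $S_{xy}$ with $y\in Q$. Let $T_Q$ be the union of the $S_{x'y'}$ over all $y'$ with a neighbor in $Q$. Each $y'$ has neighbors in at most $d$ groups, so $\sum_Q|T_Q|\leq dL$. By Lemma \ref{lem:gadgets}(1), this case contributes at most
\[
\sum_Q|\Lambda_k\cap(S_Q\times T_Q)|\leq\sum_Q\bigl(2\gamma D|T_Q|+\theta DL\bigr)\leq\Bigl(2\gamma d+\frac{2\theta}\gamma\Bigr)DL.
\]

\medskip
\noindent\textbf{Case 2:} $y$ is heavy and the edge $yy'$ has type $k'\neq k$. The second coordinate of $\sigma(x,i)$ is an injective function of $i\in S_{xy}$. Extend it to a permutation $\rho$ of $[L]$, and define $\rho'$ in the same way from $S_{x'y'}$. If $(i,j)$ is preserved, then $(\rho(i),\rho'(j))$ lies in $\Lambda_{k'}$ when $y$ is a left vertex, and in $\Lambda_{k'}^\tr$ otherwise. By Lemma \ref{lem:gadgets}(2), the pair $(y,y')$ contributes at most $\theta DL$.

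\medskip
\noindent\textbf{Case 3:} $y$ is heavy, $\chi(y)=\chi(x)$ and $\chi(y')=\chi(x')$. By Lemma \ref{lem:gadgets}(1), the pair $(y,y')$ contributes at most $(p_{xy}p_{x'y'}+\theta)DL$.

\medskip
\noindent\textbf{Case 4:} $y$ is heavy, $\chi(y)=\chi(x')$ and $\chi(y')=\chi(x)$. All these pairs together contribute at most $DL\sum_{y:\chi(y)=\chi(x')}p_{xy}$.

\medskip
Now sum over the edges $xx'$ and divide by $|E(X^*)|=DL|E(X)|$. Case 1 and the terms $\theta DL$ in Cases 2 and 3 give at most
\[
2\gamma d+\frac{(d+2)\theta}\gamma\leq\frac\delta2+\frac\delta2.
\]
In Case 4, for fixed $x$ and $y$, at most $s$ neighbors $x'$ of $x$ have the color of $y$. Since $X$ has $|E(X)|/d$ left vertices, this case gives at most $s/d$.

It remains to bound the terms $p_{xy}p_{x'y'}$ in Case 3. Choose a random color-preserving map $\psi\colon V(X)\to V(Y)$ with independent values, such that $\psi(x)=y$ with probability at least $p_{xy}$ whenever $\chi(y)=\chi(x)$. The remaining terms add up to at most the expected fraction of edges preserved by $\psi$, which is at most $\omega(P)$.
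\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Let $P=(X_0,X_b)$ and $Q=P\otimes P^\tr$. The graphs of $Q$ are $6B$-regular, and each color occurs $8$ times in each of them. By Lemma \ref{lem:base} and \eqref{eq:product}, we have $\ov_\chi(Q)\geq\val(\Sigma)^2$. Moreover, $\omega(Q)\leq1-\beta/12$ if $\val(\Sigma)\leq1-\beta$.

Take $\lambda\in[2/3,1)$ from Theorem \ref{thm:raz} with $s=8$ and $\beta'=\beta/12$, and let $r$ be least with $\lambda^r\leq\delta/3$. Apply Proposition \ref{prop:decolor} to $Q^{\otimes r}$, with degree $(6B)^r$, class size $8^r$ and error $\delta/3$. Call the output $(G,H)$.

Statement (1) follows from \eqref{eq:product}. If $\val(\Sigma)\leq1-\beta$, then
\[
\ov(G,H)\leq\lambda^r+\Bigl(\frac8{6B}\Bigr)^r+\frac\delta3\leq\delta.
\]
Finally, $r=O(\log(1/\delta))$, so the degree $d=(6B)^rD=O((6B)^{5r}\delta^{-4})$ is at most $\delta^{-K}$ for a suitable $K$.
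\end{proof}

\section{Hardness and quantum isomorphism}

We now apply Theorem \ref{thm:transfer} to two kinds of systems. The systems of H\aa stad give Theorem \ref{thm:B}, and the magic square gives Theorem \ref{thm:C}.

\subsection{Hardness of approximate isomorphism}

\begin{theorem}\label{thm:hardness}
There are absolute constants $K$ and $\varepsilon_0>0$ such that the following hold.
\begin{enumerate}
\item For every $\delta\in(0,1/2]$ there is a $d\leq\delta^{-K}$ such that, for every $\eta>0$, it is $\NP$-hard to distinguish $\ov(G,H)\geq1-\eta$ from $\ov(G,H)\leq\delta$ for $d$-regular bipartite graphs.
\item For every $\eta>0$, it is $\NP$-hard to distinguish $\ov(G,H)\geq1-\eta$ from $\ov(G,H)\leq1-\varepsilon_0$ for graphs of maximum degree $3$.
\end{enumerate}
\end{theorem}

By the last fact in \S\ref{sec:basics}, the degree in (1) must be at least $1/\delta$. So its dependence on $\delta$ is optimal up to the value of $K$.

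H\aa stad \cite{Hastad} proved the following. For every $\eta>0$, given linear equations over $\F_2$ with three variables each, it is $\NP$-hard to distinguish value at least $1-\eta$ from value at most $1/2+\eta$. We need the well-known regular form of this theorem, which follows by the expander method of \cite{PY}. We include a proof because the constants must not depend on $\eta$.

\begin{lemma}\label{lem:regular}
There are absolute constants $B\geq2$ and $\beta>0$ such that, for every $\eta>0$, it is $\NP$-hard to distinguish $B$-regular parity systems of value at least $1-\eta$ from those of value at most $1-\beta$.
\end{lemma}

\begin{proof}
There is an even constant $h$ such that, for each $t$, one can construct in polynomial time an $h$-regular multigraph on $t$ vertices in which every set $S$ of at most $t/2$ vertices is left by at least $|S|$ edges. Here loops count twice. To get it, take an explicit bounded-degree expander \cite[Lemma 2.1]{Dinur}, repeat each edge a suitable even number of times, and add loops.

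Start from an instance of H\aa stad's problem with $m$ equations and $\eta\leq1/4$. Give each of the $3m$ occurrences its own variable, and place one of the multigraphs on the occurrences of each original variable. For each of the $3mh/2$ edges $g$, add two variables $w_g$ and $w_g'$.

Now make $h/2+1$ copies of the occurrence variables, while the $w_g$ and $w'_g$ are shared by all copies. In each copy, impose every original equation twice, and for each edge $g=uu'$ impose
\[
u+w_g+w_g'=0\qquad\text{and}\qquad u'+w_g+w_g'=0.
\]
Every variable lies in exactly $B=h+2$ equations, and each copy has $(2+3h)m$ equations.

An assignment of the original variables extends so that all edge equations hold. Hence value at least $1-\eta$ is preserved. Conversely, suppose the original value is at most $3/4$, and consider one copy under any assignment. Give each original variable the majority value of its occurrences, and suppose $k$ occurrences disagree with the majority. At least $k$ edges have different values at their ends, and each of them has a violated equation. At least $m/4-k$ original equations are violated too. So we may take $\beta=1/(8+12h)$.
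\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hardness}]
For (1), combine Theorem \ref{thm:transfer} with Lemma \ref{lem:regular}, applied with $\eta/(2r)$ in place of $\eta$. Neither $r$ nor $d$ depends on $\eta$.

For (2), take the pair $(G,H)$ from (1) with $\delta=1/2$, and let $m$ be its number of edges. We choose splittings. A vertex has the form $(x,i)$, where $x$ is a $2r$-tuple of vertices of a cover. Group its neighbors $(x',j)$ according to the pair $(\chi(x'),j)$. The set of these pairs depends only on $(\chi(x),i)$, and we fix a binary tree with this set of leaves.

In a cover, a vertex has one or two neighbors in each adjacent color, according to whether it is a left or a right vertex. So each group is a product of $r$ singletons and $r$ two-element sets. Below the leaf of a group, put the binary tree that branches on these two-element sets in the order of the coordinates. This defines $G'$ and $H'$, which have between $4m$ and $5m$ edges.

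If $\ov(G,H)\leq1/2$, then $\ov(G',H')\leq1-1/(40d)$ by Lemma \ref{lem:split}. In the other case, the proof of (1) gives a bijection $\Phi$ that fails to preserve at most $\eta m$ edges. It applies one color-preserving bijection $\varphi_z$ to each coordinate of $x$, and it fixes $i$. All but at most $2\eta m$ vertices have all their edges preserved. At such a vertex, $\Phi$ respects the groups and acts on each group coordinatewise, so it extends to an isomorphism of the trees that respects the leaf labels.

Map the remaining trees, which have $2d$ vertices each, by arbitrary bijections. Each of them meets fewer than $3d$ edges of $G'$, so $\ov(G',H')\geq1-2d\eta$. As $d$ is an absolute constant and $\eta$ is arbitrary, (2) follows with $\varepsilon_0=1/(40d)$.
\end{proof}

\begin{remark}
Lemma \ref{lem:regular} and Theorem \ref{thm:transfer} increase the fraction of violated constraints by only a constant factor, also when $\eta$ depends on the input size. H\aa stad's problem stays hard under randomized reductions for $\eta=(\log n)^{-c}$ and every constant $c$ \cite{HKLT}. So Theorem \ref{thm:hardness} does too. For $c>1$, the corresponding gap problem for unique games can be solved in polynomial time \cite{GuptaTalwar}.
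\end{remark}

The hardness carries back to the class of matroids from which we took the construction.

\begin{corollary}
Let $\delta,\eta>0$. Given two rank $3$ sparse paving matroids with equally many elements and nonbases, it is $\NP$-hard to decide whether some bijection sends at least a $1-\eta$ fraction of the nonbases to nonbases, or none does so for more than a $\delta$ fraction.
\end{corollary}

\begin{proof}
For a $d$-regular graph $G$, let $M(G)$ have ground set $V(G)\sqcup E(G)$ and a nonbasis $\{x,x',xx'\}$ for each edge $xx'$. Two nonbases share at most one element, so $M(G)$ is a rank $3$ sparse paving matroid. A bijection $V(G)\to V(H)$ extends to a bijection of ground sets that preserves the nonbasis of each preserved edge.

Conversely, take any bijection of ground sets. An element of $E(H)$ lies in only one nonbasis. So at most $|V(G)|=2|E(G)|/d$ preserved nonbases contain a vertex that is sent to $E(H)$. All other preserved nonbases give edges preserved by one partial injection from $V(G)$ to $V(H)$. The best fraction thus lies between $\ov(G,H)$ and $\ov(G,H)+2/d$. For bipartite graphs, the latter is at most $3\ov(G,H)$. Now apply Theorem \ref{thm:hardness}(1) with $\min(\delta,1)/3$.
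\end{proof}

\subsection{Quantum isomorphic graphs with small overlap}
A \emph{magic unitary} is a square matrix of orthogonal projections on a nonzero Hilbert space whose rows and columns sum to the identity. Such a matrix is unitary. Graphs $G$ and $H$ are \emph{quantum isomorphic} if a magic unitary on a finite-dimensional space intertwines their adjacency matrices. This holds exactly when the graph isomorphism game has a perfect finite-dimensional quantum strategy \cite{AMR}.

\begin{theorem}\label{thm:quantum}
For every $\delta\in(0,1/2]$ there are quantum isomorphic regular bipartite graphs $G$ and $H$ with $\ov(G,H)\leq\delta$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:transfer} to the magic square system of Example \ref{ex:parity}, with $B=2$ and $\beta=1/6$. Then $\ov(G,H)\leq\delta$.

Call a colored pair $(X,Y)$ \emph{quantum matched} if there are finite-dimensional magic unitaries $U$ and $U'$ on the same space, indexed by the left and the right vertices respectively, whose entries vanish between different colors and which satisfy
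\begin{equation}\label{eq:intertwine}
A_XU'=UA_Y.
\end{equation}
Here $A_X$ and $A_Y$ are the biadjacency matrices. By unitarity, \eqref{eq:intertwine} implies $A_X^\tr U=U'A_Y^\tr$. So $U\oplus U'$ is a quantum isomorphism, and the transposed pair is quantum matched too. Taking tensor products of entries shows that products of quantum matched pairs are quantum matched.

We check that $(X_0,X_b)$ is quantum matched, as in \cite{AMR,CSW}. By \cite{Mermin}, there are Hermitian involutions $O_v$ on $\mathbb C^4$ such that those in a constraint $e$ commute and have product $(-1)^{b_{e,1}+b_{e,2}+b_{e,3}}$. Set
\[
\Pi_{v,a}=\tfrac12\bigl(1+(-1)^aO_v\bigr),\qquad\Pi_{e,c}=\prod_{i}\Pi_{v(e,i),\,c_i+b_{e,i}}.
\]
The projections $\Pi_{e,c}$ with $c\in C$ sum to $1$, and those with $c_i+b_{e,i}=a$ sum to $\Pi_{v(e,i),a}$. Define
\[
U_{(e,c),(e,c')}=\Pi_{e,c+c'},\qquad U'_{(v,a),(v,a')}=\Pi_{v,a+a'},
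\]
with all other entries zero. In position $((e,c),(v,a'))$, both sides of \eqref{eq:intertwine} equal $\Pi_{v,c_i+a'}$ if $v=v(e,i)$, and both vanish if $v$ is not a variable of $e$.

It follows that the pair $(X,Y)=Q^{\otimes r}$ in the proof of Theorem \ref{thm:transfer} is quantum matched, say by $U$ and $U'$. Let $A_X^k$ and $A_Y^k$ be the biadjacency matrices of the edges of type $k$. As $U$ and $U'$ are block diagonal with respect to the colors, $A_X^kU'=UA_Y^k$ for each $k$. The biadjacency matrix of $G=X^*$ is $\sum_kA_X^k\otimes\Lambda_k$, where $\Lambda_k$ is read as a $0/1$ matrix, and likewise for $H=Y^*$. Hence $U\otimes I_L$ and $U'\otimes I_L$ satisfy \eqref{eq:intertwine} for $G$ and $H$, and these graphs are quantum isomorphic.
\end{proof}

\end{document}
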